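# Badly approximable points on manifolds are winning: a short proof by a minimum principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Datta and Shao proved that weighted badly approximable points form a hyperplane absolute winning set on analytic nondegenerate manifolds, and on affine subspaces satisfying an almost optimal Diophantine condition. We prove both theorems by one short argument. The winning strategy is explicit, and its verification uses only Taylor's formula, linear algebra and classical geometry of numbers. The same argument removes the analyticity assumption and covers nondegenerate submanifolds of those affine subspaces.

## 1. Introduction

Fix weights $w_1\ge\dots\ge w_n>0$ with sum $1$. Put $\|q\|_w=\max_i|q_i|^{1/w_i}$ and
$$
\mathbf{Bad}(w)=\Big\{y\in\mathbb R^n:\ \inf_{z_0\in\mathbb Z_{>0},\ z\in\mathbb Z^n} z_0\,\|z-z_0y\|_w>0\Big\}.
$$

The *hyperplane absolute game* [BFKRW] on an open set $U\subset\mathbb R^d$ starts with Bob choosing $\beta\in(0,1/3)$ and a closed ball $B_0\subset U$. When his current ball $B$ has radius $r$, Alice chooses an affine hyperplane. Bob then chooses a closed ball in $B$, of radius at least $\beta r$, that avoids the $\beta r$-neighbourhood of this hyperplane. A set is *hyperplane absolute winning* (HAW) in $U$ if Alice can always make the intersection of Bob's balls meet it. In [DS] the new radius is exactly $\beta r$, which only restricts Bob. Countable intersections of HAW sets are HAW and have full Hausdorff dimension [BFKRW].

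### Known results

After work in the plane by Badziahin, Pollington and Velani [BPV, BV], full dimension of $\mathbf{Bad}(w)$ on nondegenerate manifolds was proved by Beresnevich [Be] in the analytic case and by Yang [Y] in the differentiable case. An, Beresnevich and Velani [ABV] proved the winning property on nondegenerate planar curves and on suitable lines. Beresnevich, Nesharim and Yang proved it on $\mathbb R^n$ [BNY1] and on analytic nondegenerate curves [BNY2]. The best result for manifolds of arbitrary dimension is the following.

**Theorem A** (Datta–Shao [DS, Theorems 1.1 and 1.2]). *Let $\phi:U\to\mathbb R^n$. The set $\phi^{-1}(\mathbf{Bad}(w))$ is HAW in $U$ in each of these cases.*

1. *$\phi(x)=(x,Ax+b)$, and there are $\kappa\in[0,1)$ and $c>0$ such that*
$$|p+b\cdot q''|+|q'+A^{\top}q''|\ge c\,\|(0,q'')\|_w^{-\kappa}$$
*for all $p\in\mathbb Z$, $q'\in\mathbb Z^d$ and $q''\in\mathbb Z^{n-d}\setminus\{0\}$. In the notation of [DS], this says $\omega_{w_{d+1},\dots,w_n}(A_b)<1$.*
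2. *$\phi(x)=(x,\varphi(x))$ is analytic and nondegenerate, that is, $1,\phi_1,\dots,\phi_n$ are linearly independent on each component of $U$.*

The proof in [DS], the only one we know, follows [BNY1, BNY2]. It uses Borel determinacy to pass to fractal measures, plays the Cantor potential game on their supports, and applies the quantitative nondivergence estimate of [KLW]. Each of the two cases needs its own lower bound in all exterior powers. Wu's recent theorems on matrices and homogeneous spaces [W1, W2] use the same machinery. The extension of these winning results to finitely smooth manifolds is listed as open in [Z, §4].

### What is new

Let $L\subset\mathbb R^n$ be an affine subspace of positive dimension. Following [K], call $\phi:U\to L$ *$m$-nondegenerate in $L$* if it is $C^m$ and, at every $x\in U$, the vectors $\partial^\alpha\phi(x)$ with $1\le|\alpha|\le m$ span the linear space parallel to $L$.

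Fix a norm on the space of affine functions on $L$. For $v=(p,q)\in\mathbb R\times\mathbb R^n$, let $\|v\|_L$ be the norm of the function $y\mapsto p+q\cdot y$ on $L$. Our Diophantine condition is that, for some $\kappa\in[0,1)$ and $c>0$,
$$
\|v\|_L\ge c\,\|q\|_w^{-\kappa}\qquad\text{for all } v=(p,q)\in\mathbb Z^{n+1}\text{ with }q\ne0. \tag{D}
$$

**Theorem 1.** *If $L$ satisfies (D) and $\phi:U\to L$ is $m$-nondegenerate in $L$, then $\phi^{-1}(\mathbf{Bad}(w))$ is HAW in $U$.*

*Deduction of Theorem A.* In case 1, let $L$ be the graph of $x\mapsto Ax+b$. Every affine parametrization of $L$ is $1$-nondegenerate in $L$. For $q=(q',q'')$, take $\|v\|_L=|p+b\cdot q''|+|q'+A^\top q''|$. If $q''\neq0$, then (D) follows from $\|q\|_w\ge\|(0,q'')\|_w$. If $q''=0$ and $q'\ne0$, it follows from $\|v\|_L\ge1$.

In case 2, take $L=\mathbb R^n$, which satisfies (D) with $\kappa=0$. By analyticity, the derivatives of $\phi$ of positive order span $\mathbb R^n$ at every point. By compactness, one order $m$ suffices on a neighbourhood of Bob's first ball. Apply Theorem 1 there. ∎

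The main contribution is the proof. It treats both cases at once and works directly in the original game. It uses no measures, nondivergence estimates, determinacy, auxiliary games or exterior algebra.

The statement is also stronger than Theorem A. It needs only the derivatives that occur in the definition of nondegeneracy, and it allows curved submanifolds of proper affine subspaces. Like [DS], we do not treat the borderline exponent $1$.

### Outline and credit

Each integer vector $v=(p,q)$ defines a function $p+q\cdot\phi$. We measure $v$ by a norm depending on a time $t$ and on Bob's ball at scale $s$. On the diagonal $s=t$, absence of short vectors means bad approximability. On the edge $s=0$, it follows from (D).

We minimize a corrected sum of logarithms of successive minima over $(t,s)$. A very negative minimum would produce a subspace of short vectors that Alice could see well in advance. She has kept one function in this subspace away from zero. This lets us lower the minimum by decreasing either $t$ or $s$, which is a contradiction.

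Several ideas have earlier sources.

- A second parameter with a small linear allowance comes from [BNY1, BNY2]. An alternative between two deformations also occurs there, and is isolated in [W1, §4].
- Sums of logarithms of successive minima are standard in parametric geometry of numbers [SS].
- A correction quadratic in the dimension occurs in the height functions of [EMM].
- The induction in Lemma 3(b) goes back to Schmidt [S]; compare [FKMS, §3].

## 2. Two lemmas

We use two classical theorems [C, Chapters V and VIII].

*Minkowski's second theorem.* The product of the successive minima of a lattice in a $k$-dimensional Euclidean space equals its covolume, up to a factor bounded above and below in terms of $k$.

*Mahler's criterion.* A family of unimodular lattices is relatively compact if and only if the lengths of their nonzero vectors are bounded away from zero.

The first lemma is the usual dual description of $\mathbf{Bad}(w)$.

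**Lemma 2.** *Suppose that the vectors*
$$\big(e^t(p+q\cdot y),\,e^{-w_1t}q_1,\dots,e^{-w_nt}q_n\big),\qquad t\ge0,\quad (p,q)\in\mathbb Z^{n+1}\setminus\{0\},$$
*are bounded away from zero. Then $y\in\mathbf{Bad}(w)$.*

*Proof.* For each $t$ these are the nonzero vectors of a unimodular lattice. Its dual consists of the vectors
$$\big(e^{-t}z_0,\ e^{w_1t}(z_1-z_0y_1),\dots,e^{w_nt}(z_n-z_0y_n)\big),\qquad z_0,\dots,z_n\in\mathbb Z.$$
By Mahler's criterion and continuity of duality, all nonzero dual vectors have sup norm at least some $c\in(0,1)$. Given $z_0\ge1$, take $e^t=2z_0/c$. Then $e^{w_it}|z_i-z_0y_i|\ge c$ for some $i\geq 1$, so $z_0\|z-z_0y\|_w\ge c^{1+1/w_n}/2$. ∎

Now fix $\beta$ and $B_0$. We say that Alice *waits* when she chooses a hyperplane through the centre of the current ball. This at least halves the radius. So if the current radius is at least $\varepsilon$, she can wait for a ball with radius in $[\beta\varepsilon,\varepsilon]$. Write $|f|_B=\sup_B|f|$.

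**Lemma 3.** *Let $m\ge0$, and let $\mathcal E$ be a finite-dimensional space of $C^m$ functions on $U$. Suppose that no nonzero $f\in\mathcal E$ has all its derivatives of orders $0,\dots,m$ vanishing at a point of $B_0$. Then there are $\rho,\theta\in(0,1)$ such that the following hold for every $f\in\mathcal E$ and every ball $B\subset B_0$ of radius $r\le\rho$.*

*(a) Uniformly in $f$, $B$ and $x\in B$,*
$$|f|_B\asymp\Big(\sum_{|\alpha|\le m}r^{2|\alpha|}\,|\partial^\alpha f(x)|^2\Big)^{1/2}.$$

*(b) Starting from $B$, Alice can force Bob to reach a ball of radius at least $\theta r$ on which $|f|\ge\theta|f|_B$ everywhere.*

*Proof.* Assume $f\neq0$, and fix a norm on $\mathcal E$. Let $P$ be the Taylor polynomial of $f$ of order $m$ at $x$. By rescaling and equivalence of norms on polynomials of degree at most $m$, the right side of (a) is comparable to $|P|_B$. The hypothesis and compactness therefore give $|P|_B\gg r^m\|f\|$. Taylor's formula gives $|f-P|_B=o(r^m)\|f\|$, uniformly as $r\to0$. Hence
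$$|f-P|_B=o(1)\,|P|_B.$$
This proves (a). It also reduces (b) to polynomials $P$ of degree at most $m$, with $\theta$ depending only on $m,d,\beta$.

For polynomials we use induction on the degree. Rescale so that $B$ is the unit ball and $|P|_B=1$. If $|\nabla P|\le1/4$ on $B$, then $|P|\ge1/2$ on $B$ and we are done. This covers degree zero.

Otherwise, apply the induction hypothesis to the first partial derivative with the largest supremum. Alice reaches a ball of radius at least $c$ on which $|\nabla P|\ge c$, where $c=c(m,d,\beta)>0$. She then waits for a ball of radius $r'\in[\beta\varepsilon,\varepsilon]$, where $\varepsilon\le c$ is chosen below. On this ball, $P$ differs from its linearization $\ell$ at the centre by at most $Cr'^2$, where $C=C(m,d)$. She plays the hyperplane $\{\ell=0\}$. With $\varepsilon=\min\{c,c\beta/(2C)\}$, Bob's next ball has radius at least $\beta^2\varepsilon$, and on it
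$$|P|\ge c\beta r'-Cr'^2\ge c\beta^2\varepsilon/2. \qquad ∎$$

## 3. The strategy

Assume the hypotheses of Theorem 1, and put $N=n+1$. For $v=(p,q)\in\mathbb R^N$, define
$$
f_v=p+q\cdot\phi,\qquad Q_t(v)=\Big(\sum_{i=1}^n e^{-2w_it}q_i^2\Big)^{1/2}.
$$
If the derivatives of $f_v$ of orders $0,\dots,m$ vanish at a point, then nondegeneracy shows that $p+q\cdot y$ vanishes on $L$. So Lemma 3 applies to $\mathcal E=\{f_v:v\in\mathbb R^N\}$.

**Opening.** Let $a$ be the least index for which the coordinate $y_a$ is not constant on $L$, and put $\lambda=1+w_a\in(1,2]$. We may assume that, for some $j$,
$$
\partial_j\phi_a\ \text{ has no zero on } B_0. \tag{1}
$$
In Theorem A this is automatic, with $a=j=1$. In general, at every point some derivative $\partial^\alpha\partial_j\phi_a$ with $|\alpha|\le m-1$ is nonzero. By compactness, Alice can wait until one such derivative has no zero on Bob's ball. She then waits further and applies Lemma 3(b), with $\mathcal E=\mathbb R\,\partial_j\phi_a$ and order $m-1$. We rename the resulting ball $B_0$.

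Let $\rho,\theta$ be the constants of Lemma 3 for $\mathcal E=\{f_v\}$. After more waiting, we may assume that $B_0$ has radius $r_0\le\rho$.

**Constants.** Put
$$
\delta=\frac{(1-\kappa)w_n}{2},\qquad \eta=\frac{\delta}{N^2},\qquad K=\Big\lceil\frac{13m}{\eta}\Big\rceil,\qquad M=n(3K+1).
$$
Choose $\sigma>0$ with $e^{-\lambda\sigma}<\beta\theta^M$.

**Rounds.** There is one round for each $s\in\{\sigma,2\sigma,3\sigma,\dots\}$. It begins at Bob's first ball of radius at most $r_0e^{-\lambda s}$, which we call $B(s)$. Let $h(s)$ be the largest of the numbers $\sigma,2\sigma,4\sigma,8\sigma,\dots$ of which $s$ is an integer multiple. For each of the $M$ pairs
$$
t\in\{s,\ s+h(s),\ \dots,\ s+3Kh(s)\},\qquad k\in\{1,\dots,n\},
$$
Alice selects one vector as follows.

> Let $V$ be the real span of $k$ independent integer vectors realizing the first $k$ successive minima of $\mathbb Z^N$ for the norm
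> $$e^t|f_v|_{B(s)}+Q_t(v). \tag{2}$$
> Select a nonzero $u\in V$ that maximizes $|f_u|_{B(s)}/Q_t(u)\in[0,\infty]$.

The maximum exists by compactness, since the numerator and denominator do not vanish together.

Alice applies Lemma 3(b) to the $M$ functions $f_u$, one after another, and then waits. She finishes before the next round begins, because after these $M$ applications the radius is still at least $\theta^M\beta r_0e^{-\lambda s}>r_0e^{-\lambda(s+\sigma)}$.

Bob's balls shrink to a point $x$. It remains to prove that $\phi(x)\in\mathbf{Bad}(w)$.

## 4. Norms at the outcome

From now on, implied constants may depend on $x$ and on the data fixed so far. They never depend on $v,t,s$, or on the parameters $H,T$ of §5.

For real $t,s\ge0$, define
$$
J_s(v)=\Big(\sum_{|\alpha|\le m}e^{-2\lambda|\alpha|s}\,|\partial^\alpha f_v(x)|^2\Big)^{1/2},\qquad
\|v\|_{t,s}=\big(e^{2t}J_s(v)^2+Q_t(v)^2\big)^{1/2}.
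$$
Each $\|\cdot\|_{t,s}$ is a Euclidean norm on $\mathbb R^N$, and
$$
\|v\|_{t',s'}\le e^{|t-t'|+2m|s-s'|}\,\|v\|_{t,s}. \tag{3}
$$

Every ball $B$ of round $s$ contains $x$ and has radius $\asymp e^{-\lambda s}$. By Lemma 3(a), it satisfies $|f_v|_B\asymp J_s(v)$. Thus, for every round $s$,
$$
|f_v|_{B(s)}\asymp J_s(v)\ \text{ for all } v,\qquad
J_s(u)\ll|f_u(x)|\ \text{ for each $u$ selected in round } s. \tag{4}
$$

Let $\mu_1(t,s)\le\dots\le\mu_N(t,s)$ be the logarithms of the successive minima of $\mathbb Z^N$ for $\|\cdot\|_{t,s}$. They are continuous by (3). Put $S_k=\mu_1+\dots+\mu_k$ and $S_0=0$.

**Lemma 4.** *For $t,s\ge0$:*

*(i) $\mu_1(t,s)\ge\delta t-2ms-O(1)$;*

*(ii) $S_N(t,s)\ge\max\{0,t-s\}-O(1)$;*

*(iii) if $s\ge t$, then $\|v\|_{t,s}\asymp e^t|f_v(x)|+Q_t(v)$.*

*Proof.* (i) By (3) we may take $s=0$. Let $v=(p,q)$ be a nonzero integer vector. If $q=0$ or $Q_t(v)\ge e^{\delta t}$, then $\|v\|_{t,0}\ge e^{\delta t}$. Otherwise $0<\|q\|_w\le e^{(1+\delta/w_n)t}$. By nondegeneracy, $J_0$ defines a norm on the affine functions on $L$. So (D) gives
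$$e^tJ_0(v)\gg e^{(1-\kappa-\kappa\delta/w_n)t}\ge e^{(1-\kappa)t/2}\ge e^{\delta t}.$$

(ii) The norm $\|v\|_{t,s}$ is at least the Euclidean length of
$$\big(e^tf_v(x),\,e^{-w_1t}q_1,\dots,e^{-w_nt}q_n\big).$$
This linear function of $v$ has determinant $1$. The inequality remains true if the entry $e^{-w_at}q_a$ is replaced by $e^{t-\lambda s}\partial_jf_v(x)$, and the determinant then becomes $e^{\lambda(t-s)}\partial_j\phi_a(x)$. By (1), the covolume of $\mathbb Z^N$ is therefore $\gg\max\{1,e^{\lambda(t-s)}\}$. Apply Minkowski's theorem.

(iii) The functions $\phi_i$ with $i<a$ are constant. Hence $|\partial^\alpha f_v(x)|\ll e^{w_at}Q_t(v)$ for $\alpha\ne0$, and so
$$e^{t-\lambda|\alpha|s}|\partial^\alpha f_v(x)|\ll e^{\lambda(t-s)}Q_t(v)\le Q_t(v). \qquad ∎$$

## 5. The minimum principle

For a constant $H>0$ and $0\le k\le N$, put
$$
F_k(t,s)=S_k(t,s)-\eta k^2\,(t-s+H).
$$

**Proposition 5.** *If $H$ is large enough, then every $F_k$ is bounded below on $[0,\infty)^2$.*

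This proves Theorem 1. Indeed, $\mu_1(t,t)=F_1(t,t)+\eta H$ is then bounded below, so $\phi(x)\in\mathbf{Bad}(w)$ by Lemma 4(iii) and Lemma 2.

*Proof.* Fix $H$ large compared with all implied constants, and suppose that the conclusion fails. Let $(k,t,s)$ minimize $F_k(t,s)$ over $0\le k\le N$ and $(t,s)\in[0,T]^2$. The minimum tends to $-\infty$ as $T\to\infty$. We take $T$ large in terms of $H$.

We have $F_0=0$. Also $F_N\ge-H-O(1)$, by Lemma 4(ii) and $\eta N^2\le1$. Hence $1\le k\le n$.

**Step 1: there is room to move.** If $s\ge t$, then Lemma 4(iii) gives
$$F_k(t,s)=F_k(t,t)+\eta k^2(s-t)+O(1).$$
By minimality, $t-s\ge-O(1)$ in all cases. Since $H$ is large, there is $h\in\{\sigma,2\sigma,4\sigma,8\sigma,\dots\}$ with
$$
Kh\le t-s+H<2Kh. \tag{5}
$$
Moreover $h\ge H/(4K)$, so $h$ is also large compared with all implied constants.

By (5) and the choice of $K$, we have $10mh\le\eta(t+H)$. Using Lemma 4(i) and $N\eta\le\delta\le1$, we obtain
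$$
\begin{aligned}
F_k(t,s)/k&\ge\delta t-2ms-n\eta(t+H)-O(1)\\
&\ge\eta(t+H)-2ms-H-O(1)\\
&\ge 2m(5h-s)-H-O(1).
\end{aligned}
$$
For large $T$ this forces $s>5h$, and then $t\ge s-O(1)>h$. So both $(t-h,s)$ and $(t,s-h)$ lie in $[0,T]^2$.

Let $V$ be the span of independent integer vectors realizing the first $k$ minima for $\|\cdot\|_{t,s}$. Keep $V$ fixed, and let $\Delta(\cdot,\cdot)$ be the logarithm of the covolume of $V\cap\mathbb Z^N$ in our family of norms. By Minkowski's theorem, $S_k\le\Delta+O(1)$ everywhere, and $S_k=\Delta+O(1)$ at $(t,s)$. Since $\eta\le\eta k^2\le w_n/2$, minimality gives
$$
\Delta(t-h,s)\ge\Delta(t,s)-\tfrac12w_nh-O(1), \tag{6}
$$
$$
\Delta(t,s-h)\ge\Delta(t,s)+\eta h-O(1). \tag{7}
$$

**Step 2: Alice has seen $V$.** At $(t,s)$ we have $F_{k-1}+F_{k+1}-2F_k\ge0$. By (5), this gives
$$
\mu_{k+1}-\mu_k\ge2\eta(t-s+H)\ge26mh. \tag{8}
$$

Let $s'$ be the odd multiple of $h$ in $(s-5h,\,s-3h]$, and let $t'$ be the multiple of $h$ in $(t-h,\,t]$. Then $s'>0$ and $h(s')=h$. Also
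$$0\le t-s+2h<t'-s'<t-s+5h\le3Kh.$$
So Alice considered the pair $(t',k)$ in round $s'$.

By (3) and (4), her norm (2) for this pair differs from $\|\cdot\|_{t,s}$ by a factor of at most $e^{11mh+O(1)}\le e^{12mh}$. In her norm, $V$ therefore contains $k$ independent integer vectors of length at most $e^{\mu_k+12mh}$. Every integer vector outside $V$ has length at least $e^{\mu_{k+1}-12mh}$, which is larger by (8). Hence the subspace she used was $V$. Let $u\in V$ be the vector she selected.

**Step 3: one of (6) and (7) fails.**

*Case 1: $Q_{t-h}(u)\le e^{t-h}J_s(u)$.* Let $\tau_1\ge\dots\ge\tau_k$ be the singular values of the identity map
$$(V,\|\cdot\|_{t,s})\to(V,\|\cdot\|_{t-h,s}).$$
In this case $\|u\|_{t-h,s}\le\sqrt2\,e^{-h}\|u\|_{t,s}$, so $\tau_k\le\sqrt2\,e^{-h}$.

The equations $q_1=\dots=q_{i-1}=0$ define a subspace of $V$ of codimension at most $i-1$, on which the map has norm at most $e^{w_ih}$. By the min–max principle, $\tau_i\le e^{w_ih}$. Since $k\le n$,
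$$
\tau_1\cdots\tau_k\le\sqrt2\,e^{(w_1+\dots+w_{k-1}-1)h}\le\sqrt2\,e^{-w_nh}.
$$
Thus $\Delta(t-h,s)\le\Delta(t,s)-w_nh+O(1)$. This contradicts (6), because $h$ is large.

*Case 2: $Q_{t-h}(u)>e^{t-h}J_s(u)$.* Note that $Q_{t_1}\le e^{t_2-t_1}Q_{t_2}$ whenever $t_1\le t_2$. By Alice's guarantee (4),
$$
e^tJ_{s'}(u)\ll e^t|f_u(x)|\le e^tJ_s(u)<e^hQ_{t-h}(u)\le e^{2h+t'-t}Q_{t'}(u).
$$
She chose $u$ to maximize $|f_u|_{B(s')}/Q_{t'}(u)$ on $V$. By (4), the same bound therefore holds for every $v\in V$:
$$
e^tJ_{s'}(v)\ll e^{2h+t'-t}Q_{t'}(v)\le e^{2h}Q_t(v).
$$
Since $s-h\ge s'+2h$ and $\lambda\ge1$, separating the term $\alpha=0$ in $J_{s-h}$ gives
$$
e^tJ_{s-h}(v)\le e^t|f_v(x)|+e^{t-2h}J_{s'}(v)\ll e^t|f_v(x)|+Q_t(v).
$$
So $\|v\|_{t,s-h}\ll\|v\|_{t,s}$ on $V$, and $\Delta(t,s-h)\le\Delta(t,s)+O(1)$. This contradicts (7), because $h$ is large.

Both cases are impossible. This proves Proposition 5, and with it Theorem 1. ∎
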